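\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[No carries in two bases and few in a third]
{Doubling with no carries in two bases and few in a third}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graham asked whether $\binom{2n}{n}$ is prime to $105$ infinitely often. We show that along an infinite sequence it is prime to $21$ and contains the prime $5$ only $o(\log n)$ times, and likewise with $35$ and $3$. More generally, any two odd primes other than the pair $3,5$ can be avoided completely while further odd primes occur $o(\log n)$ times. This holds throughout the range allowed by Pomerance's heuristic, and the number of such $n$ has the predicted exponent. The proof builds $n$ by a Markov chain which never makes a carry in the first two bases. Its residues in the other bases are shown to have entropy within a constant of the maximum.
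\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Write $3160$ in bases $3$, $5$ and $7$, and add it to itself:
\[
\begin{array}{r} 11100001\\ 11100001\\ \hline 22200002\end{array}
\qquad\quad
\begin{array}{r} 100120\\ 100120\\ \hline 200240\end{array}
\qquad\quad
\begin{array}{r} 12133\\ 12133\\ \hline 24266\end{array}
\]
None of the three sums needs a carry. By Kummer's theorem, the exponent $v_b(n)$ of a prime $b$ in $\binom{2n}{n}$ is the number of carries when $n$ is doubled in base $b$. So $\binom{6320}{3160}$ is prime to $105$. Graham asked whether infinitely many $n$ behave like $3160$.

For an odd prime $b$, the chance that a random $n\le X$ doubles without a carry is about $X^{-\kappa_b}$, where
\[ \kappa_b=1-\log_b\frac{b+1}{2}. \]
Pomerance \cite{Po} treats different bases as independent. This predicts about $X^s$ integers with no carry in any of the chosen bases, provided that $s=1-\sum_b\kappa_b$ is positive. For $3,5,7$ one gets $s=0.0259\ldots$, and every other triple of odd primes gives a larger value.

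We prove this prediction when two of the bases are kept entirely free of carries and the others are allowed a vanishing proportion. Let $p,q,r_1,\dots,r_k$ be distinct odd primes with $\{p,q\}\ne\{3,5\}$ and $s>0$. Theorem \ref{main} shows that, for a suitable function $\varepsilon(X)\to0$,
\[
\#\Big\{n\le X:\ \gcd\Big(\tbinom{2n}{n},pq\Big)=1,\ \ \max_j v_{r_j}(n)\le\varepsilon(X)\log X\Big\}=X^{s+o(1)}.
\]
In particular the theorem applies to every triple of odd primes, with the two largest avoided exactly. For Graham's triple one may take $pq=21$ or $pq=35$. We do not remove the last carries in the third base, so Graham's question itself is not answered here.

Earlier work gives either exact avoidance of two primes or approximate avoidance of several large ones. Erd\H os, Graham, Ruzsa and Straus \cite{EGRS} showed that $\binom{2n}{n}$ is infinitely often prime to any two given odd primes. They correct digits from left to right, and get no control in a third base. Croot, Mousavi and Schmidt \cite{CMS} formulated the weak problem, in which every prime may occur $o(\log n)$ times, and conjectured that $s>0$ is still the right condition. They obtained multiplicities at most $\varepsilon\log_b n$ for primes $b$ that are large in terms of $\varepsilon$. Bloom and Croot \cite{BC} removed this dependence on $\varepsilon$. For three primes their theorem applies when each is at least $10^{94}$. It produces $\gg_\varepsilon\log X$ integers up to $X$, and none of the primes is avoided exactly. Yu \cite{Yu} related Graham's question to projections of self-similar sets. Upper bounds with the exponent $s$ follow from the slicing theorem of Corso and Shmerkin \cite{CS}, which we also use for the lower bound.

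As in \cite{CMS} and \cite{BC}, we choose the digits of $n$ one long block at a time. Those papers abandon a block that cannot be filled well, and this creates carries in every base. We fill such a block by the two-base procedure of \cite{EGRS}. The danger is that these forced choices could keep the construction among bad positions forever. We rule this out by showing that a rule which usually offers at least two choices spreads the position almost uniformly. The argument for this is modeled on Hochman's work on the growth of entropy under convolution \cite{Ho}.

Section \ref{two} treats the bases $p$ and $q$, and shows that a second choice is usually available. Section \ref{typical} shows that a block can be filled well from a uniformly random position. Section \ref{chain} defines the Markov chain and estimates its entropy. Section \ref{count} proves the main theorem.

\section{Carries in two bases}\label{two}

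Fix distinct odd primes $p,q,r_1,\dots,r_k$ with $k\ge1$, $p<q$ and $(p,q)\ne(3,5)$. Put
\[ s_0=1-\kappa_p-\kappa_q,\qquad s=s_0-\sum_j\kappa_{r_j}, \]
and assume $s>0$. Unless stated otherwise, $C$, $c$ and implied constants are positive and depend only on these primes. We write $\|x\|$ for the distance from $x$ to $\Z$, and $b(t)$ for the least power of $b$ that is at least $t$. Legendre's formula gives
\begin{equation}\label{leg}
v_b(n)=\#\{a\ge1:\ \lfloor 2n/b^a\rfloor\text{ is odd}\}.
\end{equation}

Cut a closed interval into $b$ equal parts, with $b$ odd. The first, third, \dots, last parts are its \emph{$b$-children}. An interval $[2jb^a,(2j+1)b^a]$ with $j\in\Z$ is an \emph{even $b$-interval}. Its children are again even $b$-intervals.

A \emph{pair at scale $t$} consists of closed intervals $I,J$ with $t\le|I|<pt$ and $t\le|J|<qt$. Its \emph{descendants} at a scale $\tau<t$ are the pairs at scale $\tau$ obtained by repeatedly replacing $I$ by a $p$-child and $J$ by a $q$-child. We make the replacements in decreasing order of the length of the child, so a new child is never longer than the other interval of its pair. The \emph{depth} of a pair is
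\[ \tfrac12(|I|+|J|)-(\text{distance between the centers of $I$ and $J$}). \]
It is positive exactly when the interiors meet, and then we say that $I$ and $J$ \emph{overlap}. Translating one interval by $u$ changes the depth by at most $|u|$.

Suppose that $(I,J)$ is an overlapping descendant at scale $2$ of the pair $([0,p(t)],[0,q(t)])$. The larger of the two left endpoints is an even integer $2n$, and it is less than both right endpoints. By \eqref{leg}, $v_p(n)=v_q(n)=0$.

\begin{example}
Take $p=3$ and $q=7$. One line of descent from $([0,27],[0,49])$ is
\[ ([18,27],[0,49]),\qquad([18,27],[14,21]),\qquad([18,21],[14,21]). \]
It gives $2n=18$, and $\binom{18}{9}=48620$ is prime to $21$.
\end{example}

The first lemma is a quantitative form of the step used in \cite{EGRS}, and of Newhouse's gap lemma \cite{Ne}.

\begin{lemma}\label{split}
Let a pair have depth $\delta$. Suppose that one interval is split into children of length $t$, and that the other has length $\rho\ge t$.
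\begin{enumerate}
\item Either some child gives depth $\delta$, or two adjacent children give depths with sum $\rho-t$.
\item Two children give depth at least $\min(\delta-2t,(\rho-3t)/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be the center of the other interval. A child with center $z'$ gives depth $(\rho+t)/2-|z-z'|$, and the centers $z'$ are $2t$ apart. If $z$ lies beyond the first or last center, the two nearest children give $\delta$ and $\delta-2t$. Otherwise $z$ lies between two consecutive centers. The corresponding depths have sum $\rho-t$, and each is at least $(\rho+t)/2-2t$.
\end{proof}

Thus much depth is lost only where a power of $p$ is close to a power of $q$. For $t\ge2$ define
\[
m(t)=\frac1{20}\min\Big(t,\ \inf_{P,P'}|P-P'|\sqrt{t/\min(P,P')}\Big),\qquad \lambda(t)=\log\frac{t}{m(t)},
\]
where $P\ge t$ runs over the powers of $p$ and $P'\ge t$ over the powers of $q$. Put $\theta=\log p/\log q$. Baker's theorem \cite[Theorem 3.1]{Ba} gives a constant $A$ with
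\begin{equation}\label{baker}
\|a\theta\|\ge ca^{-A}\qquad(a\ge1),
\end{equation}
and similarly for $1/\theta$. In particular $m(t)>0$. Note that $m(t)/\sqrt t$ is nondecreasing. Part 1 of Lemma \ref{split} now gives the following.

\begin{lemma}\label{descend}
A pair of depth $\delta$ whose lengths are powers of $p$ and $q$ has, at each smaller scale $\tau\ge2$, a descendant of depth at least $\min(\delta,10m(\tau))$.
\end{lemma}

The ratio $m(t)/t$ is seldom small.

\begin{lemma}\label{tail}
For all integers $L\ge1$ and all $y\ge0$,
\[ \limsup_{N\to\infty}\frac1N\sum_{i=1}^N\max\big(\lambda(p^{iL})-y,\,0\big)\le Ce^{-y}. \]
\end{lemma}

\begin{proof}
Put $\delta_{z,h}=Ce^{-z}p^{-h/2}$. We claim that if $\lambda(p^j)>z\ge0$, then $\|(j+h)\theta\|\le\delta_{z,h}$ for some integer $h\ge0$. For $z\le\log20$ this is trivial. For larger $z$ there are $P=p^{j+h}$ and $P'$ with
\[ \frac{|P-P'|}{\min(P,P')}<20e^{-z}\sqrt{p^j/\min(P,P')}<1, \]
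and the claim follows.

The sum in the lemma is therefore at most the sum, over integers $z\ge\lfloor y\rfloor$ and $h\ge0$, of the number of $i\le N$ with $\|(iL+h)\theta\|\le\delta_{z,h}$. By Weyl's theorem this number, divided by $N$, has a limit of at most $2\delta_{z,h}$. By \eqref{baker}, the integers $a\ge0$ with $\|a\theta\|\le\delta$ are at least $c\delta^{-1/A}$ apart, and they include $0$. So the same quotient is at most $C(L+h)\delta_{z,h}^{1/A}$ for every $N$. Dominated convergence finishes the proof.
\end{proof}

From now on $L$ is a large integer, $Q=p^L$, and $T_i=Q^i$. \emph{Step $i$}, for $i\ge2$, is the passage from scale $T_i$ to scale $T_{i-1}$.

Let $t$ be a power of one of $p,q$. Call $t$ a \emph{fork} if the next larger power of the other prime is at least $3.2t$, and if any power of $p$ and any power of $q$ that both exceed $t$ differ by at least $2.2t$. Step $i$ is \emph{regular} if there is a fork $t$ with $T_{i-1}\le t\le m(T_i)/4$.

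\begin{prop}\label{fork}
\leavevmode
\begin{enumerate}
\item If step $i$ is regular, every pair with lengths $T_i$, $q(T_i)$ and depth at least $\frac23m(T_i)$ has two descendants at scale $T_{i-1}$ of depth at least $2m(T_{i-1})$.
\item The irregular steps have upper density $O(1/L)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t$ be the fork. The initial depth exceeds $2.1t$. At each split into children longer than $t$, part 1 of Lemma \ref{split} gives either one child with depth at least $2.1t$, or two with depth at least $0.1t$. If the second case never occurs, we reach the split into children of length $t$ with depth at least $2.1t$. Part 2 of that lemma then gives two children with depth at least $0.1t$. Since $0.1t\ge2m(T_{i-1})$, applying Lemma \ref{descend} to both pairs proves part 1.

For part 2, note that $q\ge7$, and put
\[
(g,h,U)=\begin{cases}(q,\ p,\ [3.2,\,4.8])&\text{if }p\ge5,\\ (3,\ q,\ [5.2,\,6.8])&\text{if }p=3.\end{cases}
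\]
Then $h\ge5$ and $U\subset(1,h)$. Let $y=\lfloor\log^2L\rfloor$, and let $\Sigma$ be the set of $\sigma\in U$ such that $|\sigma h^a-g^j|\ge2.2$ for all $0\le a\le y$ and $j\ge1$. The conditions with $a=0$ hold throughout $U$. For each $a\ge1$, at most one $j$ can violate the condition on $U$, and it removes an interval of length at most $4.4h^{-a}$. Hence $\Sigma$ consists of at most $y+1$ intervals, of total length at least $1.6-1.1=0.5$.

For $t=g^j$, the number $\log_h(h(t)/t)$ is the fractional part of $-j\log g/\log h$. By \eqref{baker} and \cite[Chapter 2, Theorem 3.2]{KN}, any $M$ consecutive terms of this sequence have discrepancy $O(M^{-c})$. So for large $L$, every range $[T_{i-1},\sqrt Q\,T_{i-1}]$ contains a power $t$ of $g$ with $h(t)/t\in\Sigma$.

Suppose step $i$ is irregular. If this $t$ exceeds $m(T_i)/4$, then $\lambda(T_i)\ge y$. Otherwise $t$ is not a fork. Then a power of $p$ and a power of $q$, both larger than $e^yt$, differ by less than $2.2t$. The power $t'$ of $p$ in $(e^yt/p,e^yt]$ therefore has $m(t')\le t$. In both cases $[T_{i-1},T_i]$ contains a power of $p$ at which $\lambda\ge y-\log p$. Lemma \ref{tail}, applied to the sequence of all powers of $p$, shows that such $i$ have upper density $O(Le^{-y})$.
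\end{proof}

\emph{Remark.} The primes $3$ and $5$ have no forks. This is the only reason for excluding that pair.

\section{Carries from a typical position}\label{typical}

Fix $0<\varepsilon<s$. Let $B=\{q,r_1,\dots,r_k\}$ and $d=k+1$. Consider step $i$, and write $T=T_i$ and $\tau=T_{i-1}$. A \emph{position} is a point $x=(x_b)_{b\in B}$ of the torus
\[ \Omega_i=\prod_{b\in B}\R/M_{b,i}\Z,\qquad M_{b,i}=2b(T_i). \]
A \emph{block} is an integer $0\le\xi<Q$ whose base $p$ digits are all less than $p/2$. Repeatedly taking $p$-children of $I=[x_q,x_q+T]$ leads to the intervals
\[ I_\xi=[x_q+2\tau\xi,\ x_q+2\tau\xi+\tau], \]
one for each block. The interval $I$ overlaps at most one even $q$-interval $J$ of length $q(T)$. Call $x$ \emph{alive} if there is such a $J$. In that case we make three definitions.
\begin{itemize}
\item A block $\xi$ is \emph{safe} if $I_\xi$ belongs to a descendant of $(I,J)$ at scale $\tau$ of depth at least $2m(\tau)$.
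\item A safe block $\xi$ is \emph{clean} if the following holds for each $r\in\{r_1,\dots,r_k\}$. For all but at most $\varepsilon\log Q$ of the powers $r^a\in[\tau,T)$, the integer $\lfloor y/r^a\rfloor$ is even for every $y\in x_r+2\tau\xi+[-\tau,2\tau]$.
\item The position $x$ is \emph{good} if it has at least $Q^{s-\varepsilon}$ clean blocks, and \emph{bad} otherwise.
\end{itemize}
These notions do not depend on the real representatives of the $x_b$. Each $I_\xi$ overlaps at most one even $q$-interval of length $q(\tau)$, so distinct overlapping descendants give distinct blocks.

\begin{prop}\label{mostgood}
Let $\beta_i$ be the Haar probability in $\Omega_i$ of the set of positions that are alive and bad. Then
\[ \lim_{L\to\infty}\ \limsup_{N\to\infty}\ \frac1N\sum_{i=2}^N\beta_i=0. \]
\end{prop}

The proof combines a lower bound at most positions with an upper bound at all positions. The density argument in the first lemma is of the kind used by Mauldin and Simon \cite{MS} for Bernoulli convolutions.

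\begin{lemma}\label{manysafe}
Fix $0<\zeta<1$. The conclusion of Proposition \ref{mostgood} holds for the set of alive positions with fewer than $Q^{s_0-3\zeta}$ safe blocks.
\end{lemma}

\begin{proof}
Rescale so that $I=[0,1]$ and $J=[z,z+\alpha]$, where $1\le\alpha<q$ and $-\alpha<z<1$. At first let $\log_q\alpha$ be uniform on $[0,1)$. At scale $t=p^{-j}$ the descendants have lengths $t$ and $\alpha_jt$, where $\log_q\alpha_j\equiv\log_q\alpha+j\theta\pmod1$. Their total number, overlapping or not, is $N_j\asymp t^{-1-s_0}$.

Let $Y$ and $Y'$ be independent points of $[0,1]$, obtained by choosing uniformly random $p$-children, respectively $q$-children, forever. The law of $(Y,Y')$ gives mass $O(\rho^{1+s_0})$ to discs of radius $\rho$, so it has finite $1$-energy. By Marstrand's projection theorem \cite[Theorem 9.7]{Ma}, almost every projection of such a measure is absolutely continuous. Thus $Y-\alpha Y'$ has a density $f_\alpha$ for almost every $\alpha$. Conditioning on the descendant that contains the two points gives, almost everywhere,
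\begin{equation}\label{selfsim}
f_\alpha(z)=\frac1{N_jt}\sum_{(I',J')}f_{\alpha_j}\Big(\frac{\min J'-\min I'}{t}\Big).
\end{equation}

We claim that $f_\alpha(z)>0$ for almost every $(\alpha,z)$. Choose a set of $\alpha$ of positive measure on which $\{f_\alpha>0\}$ has measure at least some $c>0$. By ergodicity of the rotation, for almost every $\alpha$ infinitely many $\alpha_j$ lie in this set. By Lemma \ref{split}, every $z\in(-\alpha,1)$ has a descendant of nonnegative depth at each scale. For these $j$, the corresponding term of \eqref{selfsim} shows that $\{f_\alpha>0\}$ has measure at least $ct$ within distance $(1+q)t$ of $z$. So $\{f_\alpha=0\}$ has no density point in $(-\alpha,1)$, and the claim follows.

Now take $j=\lfloor(1-\zeta)L\rfloor$. Discard the terms of \eqref{selfsim} in which the value of $f_{\alpha_j}$ exceeds $Q^\zeta$ or the depth is less than $Q^{-\zeta}t$. Since $\alpha_j$ has the same law as $\alpha$, dominated convergence shows that the integral of the discarded part over $(\alpha,z)$ tends to $0$ as $L\to\infty$. By the claim, the remaining part is at least $1/L$ outside a set of measure $o(1)$. Outside this set there are at least
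\[ N_jt\,Q^{-\zeta}/L\ \ge\ Q^{s_0-3\zeta} \]
descendants at scale $t$ of depth at least $Q^{-\zeta}t\ge1/Q$.

For fixed $L$, the set of $(\alpha,z)$ having at least $Q^{s_0-3\zeta}$ descendants at scale $t$ of depth at least $1/Q$ is a finite union of polygons. The ratios that actually occur are $\alpha=q(T_i)/T_i$, and their logarithms to base $q$ are equidistributed. So the estimate also holds on average over $i$. In the original units these descendants have depth at least $\tau$. By Lemma \ref{descend}, each leads to a different safe block.
\end{proof}

The upper bound rests on the following result, which is the case of lines in the higher rank slicing theorem of Corso and Shmerkin.

\begin{theorem}[\cite{CS}]\label{cs}
Let $b_1,\dots,b_l\ge2$ be pairwise multiplicatively independent integers. Let $A_j\subset\R/\Z$ be closed sets with $b_jA_j\subset A_j$, regarded as subsets of $[0,1)$. Put $\sigma=\max\big(0,\,1-\sum_j(1-\dim_HA_j)\big)$. For all nonconstant affine maps $g_j$, the set $\bigcap_jg_j(A_j)$ has upper box dimension at most $\sigma$.
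\end{theorem}

We need a version for near intersections. It follows by Furstenberg's magnification argument \cite{Fu}.

\begin{lemma}\label{tube}
In the setting of Theorem \ref{cs}, fix $\Lambda\ge1$. As $Q\to\infty$, the number of integers $0\le\xi<Q$ with
\[ \operatorname{dist}(c_j+a_j\xi/Q,\ A_j)\le\Lambda/Q\qquad(1\le j\le l) \]
is at most $Q^{\sigma+o(1)}$, uniformly in $c_j\in\R/\Z$ and $a_j\in[1/\Lambda,\Lambda]$.
\end{lemma}

\begin{proof}
Given slopes $a_j\in[1,b_j]$ and shifts $c_j$, consider the tree of closed dyadic intervals $E\subset[0,1]$ such that $c_j+a_jE$ meets $A_j$ for every $j$. It suffices to show that these trees have at most $2^{(\sigma+o(1))n}$ nodes at level $n$, uniformly. Indeed, take $2^n\asymp Q$. Cutting $[0,1]$ into boundedly many parts and multiplying by powers of the $b_j$ normalizes the slopes. Boundedly many changes of the $c_j$ then account for the error $\Lambda/Q$.

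Suppose that for some $\rho>\rho'>\sigma$ and arbitrarily large $n$ there is a tree with at least $2^{\rho n}$ nodes at level $n$. Give these nodes equal masses with sum $1$. Choose a node $E$, at some level $e\le n$, which maximizes $2^{\rho'e}$ times the mass below $E$. The maximum is at least $1$, and the mass is at most $2^{n-e-\rho n}$. Hence $n-e\ge(\rho-\rho')n$.

Rescale $E$ to $[0,1]$ and normalize its mass. Since $b_jA_j\subset A_j$, the subtree below $E$ is contained in a tree of the same kind. By maximality, its nodes at each level $h\le n-e$ have mass at most $2^{-\rho'h}$. Pass to a subsequence along which the slopes, shifts and measures converge. The limit measure gives mass $O(u^{\rho'})$ to intervals of length $u$. It is supported on $\{y\in[0,1]:c_j+a_jy\in A_j\text{ for all }j\}$, with the limiting slopes and shifts. This set thus has dimension at least $\rho'$. But it is contained in a finite union of intersections as in Theorem \ref{cs}, a contradiction.
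\end{proof}

Let $K_b\subset\R/\Z$ be the set of points having a base $b$ expansion with all digits less than $b/2$. It is closed and invariant under multiplication by $b$, and has dimension $1-\kappa_b$.

\begin{proof}[Proof of Proposition \ref{mostgood}]
In this proof $r$ runs over $r_1,\dots,r_k$. For $\eta>0$ let
\[ A_r=\{z\in\R/\Z:\ \{r^jz\}\in[\eta,\tfrac12-\eta]\text{ for all }j\ge0\}. \]
Given any bound on the length of runs of equal digits, $A_r$ contains all points of $K_r$ obeying that bound once $\eta$ is small. So $\dim_HA_r\to1-\kappa_r$ as $\eta\to0$. Fix $\eta$ such that
\[ s':=s_0-\sum_r(1-\dim_HA_r)\ge s-\varepsilon/2. \]
Next fix an integer $w$ with $3^{1-w}<\eta$, and put
\[ u=\frac{\varepsilon}{2w},\qquad \zeta=\min\Big(\frac{\varepsilon}{10},\frac{u^2}{30k}\Big). \]
By Lemma \ref{manysafe}, we may fix an $x_q$ with at least $Q^{s_0-3\zeta}$ safe blocks. It remains to show that independent uniform $x_r$ make $x$ good with probability $1-o(1)$, uniformly in $i$ and $x_q$.

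Call a safe block $\xi$ a \emph{hit} if $(x_r+2\tau\xi)/M_{r,i}$ is within $1/Q$ of $A_r$ for every $r$. The $1/Q$-neighborhood of $A_r$ has measure at least $Q^{\dim_HA_r-1-o(1)}$. So for large $L$ the expected number of hits is at least $Q^{s'-4\zeta}$. On the other hand, a safe block has $\xi/Q\in K_p$, and $(x_q+2\tau\xi)/M_{q,i}$ is within $O(1/Q)$ of $K_q$. By Lemma \ref{tube}, there are never more than $Q^{s'+\zeta}$ hits. Hence the set $\mathcal E$ of $(x_r)$ with at least $Q^{s'-5\zeta}$ hits has probability at least $Q^{-6\zeta}$.

Record the first $L_r=\lfloor\log_rQ\rfloor$ base $r$ digits of each $x_r/M_{r,i}$. This is a word of at most $k\log Q$ independent letters. For a set $E$ of words of $n$ independent letters, the chance of being at Hamming distance at least $y$ from $E$ is at most $e^{-y^2/(4n)}/\mathbb P(E)$; see \cite[Section 2.1]{Ta}. So, except with probability $Q^{6\zeta-u^2/(4k)}=o(1)$, the word of $x$ differs in at most $u\log Q$ places from the word of some $x^*\in\mathcal E$.

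We check that every hit $\xi$ for $x^*$ is then clean for $x$. The powers of $r$ in $[\tau,T)$ have the form $r^a=r(T)r^{-j}$ with $1\le j\le L_r+1$. For all but at most $wu\log Q+w+1\le\varepsilon\log Q$ of these $j$, we have $j+w\le L_r$ and the two words agree in the base $r$ places $j+1,\dots,j+w$. For such $j$, and any $y\in x_r+2\tau\xi+[-\tau,2\tau]$, the point $r^jy/M_{r,i}$ is within
\[ r^{-w}+2r^j/Q\le3r^{-w}<\eta \]
of $A_r$. Its fractional part is therefore less than $1/2$, which says that $\lfloor y/r^a\rfloor$ is even. Since $s'-5\zeta\ge s-\varepsilon$, the position $x$ is good.
\end{proof}

\section{Choosing the digits by a Markov chain}\label{chain}

Keep $\varepsilon$ fixed, and take $L$ large enough that $Q\ge9$ and $Q^{s-\varepsilon}\ge2$. Given $N$, define random integers $X_N,X_{N-1},\dots,X_1$ as follows. Start with $X_N=0$. At step $i$, form the position $x\in\Omega_i$ with coordinates
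\[ x_b=X_i+m(T_{i-1})\,\omega_b\qquad(b\in B), \]
where the $\omega_b$ are fresh independent variables, uniform on $[-1,1]$. If $x$ is good, choose $\xi$ uniformly among its clean blocks. Otherwise choose $\xi$ uniformly among its safe blocks. Put
\[ X_{i-1}=X_i+2T_{i-1}\xi. \]
The noise makes the choice insensitive to very small changes in the residues of $X_i$.

The chain never gets stuck. By induction, $[X_i,X_i+T_i]$ is the first member of a pair of depth at least $m(T_i)$ descended from $([0,T_N],[0,q(T_N)])$. Indeed $m(T_{i-1})\le m(T_i)/3$, so after the noise is added the depth is still at least $\frac23m(T_i)\ge2m(T_{i-1})$. Thus $x$ is alive, and Lemma \ref{descend} provides a safe block. For any safe block, removing the noise leaves depth at least $m(T_{i-1})$. By Proposition \ref{fork}, we also have
\begin{equation}\label{half}
\max_{\xi_0}\mathbb P(\xi=\xi_0\mid X_i)\le\tfrac12\qquad\text{at every regular step.}
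\end{equation}

To measure how well the residues of $X_i$ are spread, put
\[ V_{i,n}(y)=\big(\lfloor Q^ny/M_{b,i}\rfloor\bmod Q^n\big)_{b\in B}\in(\Z/Q^n\Z)^d \]
and
\[ D_i(n)=dn\log Q-H(V_{i,n}(X_i)), \]
where $H$ is Shannon entropy. Trivially $0\le D_i(1)\le d\log Q$. On average there is a bound that does not grow with $Q$.

\begin{theorem}\label{entropy}
There is a constant $C$, depending only on the primes, such that for all sufficiently large $L$,
\[ \limsup_{N\to\infty}\frac1N\sum_{i=1}^ND_i(1)\le C. \]
\end{theorem}

The idea is that the increments of the chain add almost no entropy to the finer digits of the residues. The same must then be true of a sum of many independent copies of these increments. But such a sum is nearly equidistributed, so there was little entropy left to gain. Two lemmas supply the equidistribution.

The first allows for possible linear relations among the numbers $1/\log b$. It does so by restricting to exponential curves, as in \cite{CMS}.

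\begin{lemma}\label{dioph}
Let $\alpha(i)=(T_i/b(T_i))_{b\in B}$. For $h\in\Z^d\setminus\{0\}$ and $0<\delta<1$, the set of $i$ with $\|h\cdot\alpha(i)\|\le\delta$ has upper density $O_L(|h|_\infty\delta^{1/d})$.
\end{lemma}

\begin{proof}
We have $\alpha_b(i)=b^{-\{\phi_b\}}$, where $\phi=(-iL\log_bp)_{b\in B}$. These points $\phi$ equidistribute in a closed subgroup $\Gamma$ of $(\R/\Z)^d$. Each $\log_bp$ is irrational, so $\Gamma$ maps onto every coordinate circle. In particular the discontinuities of the fractional parts have Haar measure zero, and it suffices to bound the Haar measure of $\{\|h\cdot\alpha\|\le\delta\}$.

The Lie algebra of $\Gamma$ is a rational subspace lying in no coordinate hyperplane. So it contains an integer vector $w$ with no zero coordinate. By Fubini's theorem it suffices to prove the bound on each circle $\phi+uw$, $0\le u\le1$. This circle splits into $O_L(1)$ arcs, on each of which
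\[ f(u):=h\cdot\alpha=\sum_bh_bc_be^{-uw_b\log b},\qquad c_be^{-uw_b\log b}\in(1/b,1]. \]
The numbers $w_b\log b$ are distinct and nonzero. Inverting a Vandermonde matrix gives $\max_{1\le j\le d}|f^{(j)}(u)|\gg_L|h|_\infty$ at every $u$. The derivatives of order at most $d+1$ are $O_L(|h|_\infty)$. After a further subdivision into $O_L(1)$ arcs, each arc has a single $j\le d$ with $|f^{(j)}|\gg_L1$ throughout. Van der Corput's sublevel estimate shows that $f$ is within $\delta$ of a given integer on a set of measure $O_L(\delta^{1/j})$. Only $O(|h|_\infty)$ integers are relevant.
\end{proof}

\begin{lemma}\label{sum}
Let $K=16Q^4$ and $i>\ell$. Run $K$ independent copies of the chain from time $i$ to time $i-\ell$, from any attainable states. Write the sum of their total increments as $2T_{i-\ell}S$. If $\ell'$ of these $\ell$ steps are regular, then
\[ H(S)\ge\ell'(\log Q-C). \]
\end{lemma}

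\begin{proof}
Each copy contributes $\sum_{j<\ell}\xi_jQ^j$ to $S$, where $\xi_j$ is its block at step $i-\ell+j+1$. Suppose that this step is regular, and condition on all blocks of index greater than $j$ in all copies. Then $S$ is a constant plus a sum of $K$ independent variables with values in $[0,Q^{j+1})$.

The blocks of index less than $j$ contribute less than $Q^j/2$ to each variable. So by \eqref{half}, two independent samples of one variable differ by at least $Q^j/2$ with probability at least $1/2$. Each variable thus has variance at least $Q^{2j}/16$, and the conditional standard deviation $\sigma$ of $S$ is at least $Q^{j+2}$.

By the Berry--Esseen theorem, any interval of length $Q^{j+1}$ has conditional probability at most $CQ^{j+1}/\sigma$. So the conditional entropy of $\lfloor S/Q^{j+1}\rfloor$ is at least $\log(\sigma/Q^{j+1})-C$. The integer $\lfloor S/Q^{j+2}\rfloor$ has standard deviation $O(\sigma/Q^{j+2})$, so its conditional entropy is at most $\log(\sigma/Q^{j+2})+C$. Subtract, and remove the conditioning on the blocks. This gives
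\[ H\big(\lfloor S/Q^{j+1}\rfloor\ \big|\ \lfloor S/Q^{j+2}\rfloor\big)\ge\log Q-C. \]
Now sum over the regular steps, using the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Fix $L$. Pass to a sequence of $N$ that attains the upper limit and along which
\[ G(n)=\lim\frac1N\sum_iD_i(n) \]
exists for every $n$. Averages over $i$ are upper limits along this sequence.

We use two elementary facts. First, $V_{i,n}$ is additive up to carries:
\begin{equation}\label{carry}
V_{i,n}(y+y')-V_{i,n}(y)-V_{i,n}(y')\in\{0,1\}^d.
\end{equation}
Second, $M_{b,i-\ell}$ divides $M_{b,i}$, and their ratio is $\asymp Q^\ell$. So $V_{i,\ell+n}(y)$ and the pair $(V_{i,\ell}(y),V_{i-\ell,n}(y))$ determine each other up to $O(1)$ possibilities. Writing $W=V_{i-\ell,n}$, we get
\begin{equation}\label{cond}
H\big(W(X_i)\mid V_{i,\ell}(X_i)\big)=dn\log Q-D_i(\ell+n)+D_i(\ell)+O(1).
\end{equation}

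\smallskip
\emph{One step.} Take $\ell=1$ and $U=V_{i,1}(X_i)$. Given $U$, the position $x$ lies in a box with sides $O(T_{i-1})$. Given $X_i$, it is uniform on a box with sides $2m(T_{i-1})$. The block $\xi$ depends on $X_i$ only through $x$. So the mutual information of $X_i$ and $\xi$ given $U$ is at most $d\lambda(T_{i-1})+C$. With \eqref{carry}, this gives
\begin{align*}
H(W(X_{i-1}))&\ge H(W(X_i)\mid U,\xi)-C\\
&\ge H(W(X_i)\mid U)-d\lambda(T_{i-1})-C.
\end{align*}
Insert \eqref{cond} and average over $i$, using Lemma \ref{tail}. We obtain
\begin{equation}\label{super}
G(n+1)-G(n)\ge G(1)-C\qquad(n\ge1).
\end{equation}

\smallskip
\emph{Many steps add little entropy.} Let $R\to\infty$ through integers along which $G(R)/R$ tends to its lower limit. Put $n=\lfloor R/(6d^2)\rfloor$ and $\ell=R-n$. In the rest of the proof, $o(\cdot)$ refers to this limit, with $L$ fixed. By the choice of $R$,
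\begin{equation}\label{flat}
G(R)-G(\ell)-G(n)\le o(R).
\end{equation}

Let $a=\lceil\sqrt R\,\rceil$. For $i>\ell$, put $W=V_{i-\ell,n}$ and $U=V_{i,\ell+a}(X_i)$. Take a copy $X_i'$ of $X_i$ which is conditionally independent of it given $U$. Run the chain for $\ell$ steps from $X_i'$, and call the total increment $\Delta$. Then $\Delta$ and $X_i$ are conditionally independent given $U$.

For $j\le i$, the residues of $X_i$ and $X_i'$ modulo $M_{b,j}$ are within $CT_{i-\ell}Q^{-a}$ of each other. This persists as long as the two chains choose the same blocks. While it does, the laws of their positions at step $j$ differ in total variation by at most $CT_{i-\ell}Q^{-a}/m(T_{j-1})$. These bounds decrease geometrically in $j$. So the chains can be coupled so that $\Delta=X_{i-\ell}-X_i$ except with probability at most
\[ \pi_i=\min\big(1,\ CQ^{-a}e^{\lambda(T_{i-\ell})}\big). \]
By Lemma \ref{tail}, the average of $\pi_i$ is $o(1)$.

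Put $Z=W(X_i)$ and $Y=W(\Delta)$. Fano's inequality and \eqref{carry} give
\[ H(Z+Y\mid U)\le dn\log Q-D_{i-\ell}(n)+\pi_i\,dn\log Q+C. \]
Since $U$ refines $V_{i,\ell}(X_i)$ by a factor of $Q^{da}$, equation \eqref{cond} gives
\begin{equation}\label{Z}
-da\log Q-C\ \le\ H(Z\mid U)-dn\log Q+D_i(R)-D_i(\ell)\ \le\ C.
\end{equation}
By these two estimates and \eqref{flat}, the gain
\[ g_i=H(Z+Y\mid U)-H(Z\mid U) \]
has average at most $o(R)$.

\smallskip
\emph{Adding many copies.} Let $K=16Q^4$. Given $U$, take independent copies $\Delta_1,\dots,\Delta_K$ of $\Delta$, independent of $X_i$, and put $Y_j=W(\Delta_j)$. The Kaimanovich--Vershik inequality \cite{KV} (see also \cite[Section 4]{Ho}) says that successive independent copies of a summand add nonincreasing amounts of entropy. Hence
\[ H(Y_1+\dots+Y_K\mid U)\le H(Z+Y_1+\dots+Y_K\mid U)\le H(Z\mid U)+Kg_i. \]
Write $\sum_j\Delta_j=2T_{i-\ell}S$, so that $0\le S<KQ^\ell$, and put $W^*=W(2T_{i-\ell}S)$. By \eqref{carry}, $W^*-\sum_jY_j$ takes at most $K^d$ values. With \eqref{Z} this yields
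\begin{equation}\label{key}
D_i(R)-D_i(\ell)\le dn\log Q-H(W^*\mid U)+Kg_i+O_L(1).
\end{equation}

The variable $W^*$ records which box of side $Q^{-n}$ contains $S\alpha(i-\ell)$ modulo $1$. Suppose that
\begin{equation}\label{nonres}
\|h\cdot\alpha(i-\ell)\|>Q^{-\ell/2}\qquad\text{whenever }0<|h|_\infty\le Q^n.
\end{equation}
Majorize a box by a product of Fej\'er kernels of degree less than $Q^n$, and sum the resulting geometric series. The number of integers in $[0,KQ^\ell)$ that give any one value of $W^*$ is then at most
\[ CQ^{-dn}\big(KQ^\ell+Q^{dn+\ell/2}\big)\le CKQ^{\ell-dn}, \]
because $n\le\ell/(5d^2)$. Apply Lemma \ref{sum} after conditioning on the starting states of the copies. Under \eqref{nonres} we get
\begin{align*}
dn\log Q-H(W^*\mid U)&\le\ell\log Q-H(S\mid U)+O_L(1)\\
&\le C\ell+(\ell-\ell')\log Q+O_L(1).
\end{align*}
By Proposition \ref{fork}, the average of $(\ell-\ell')\log Q$ is at most $C\ell$. By Lemma \ref{dioph}, condition \eqref{nonres} fails on a set of $i$ of upper density $O_L(Q^{(d+1)n-\ell/(2d)})=o(1)$. On that set we use the trivial bound $dn\log Q$.

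Averaging \eqref{key} now gives $G(R)-G(\ell)\le C\ell+o(R)$. By \eqref{super}, the left side is at least $n(G(1)-C)$. Since $\ell/n\to6d^2-1$, it follows that $G(1)\le C$.
\end{proof}

\emph{Remark.} This proof never used the meaning of a clean block. It applies to any rule for choosing safe blocks that depends only on the position $x$ and satisfies \eqref{half}.

\section{Counting central binomial coefficients}\label{count}

\begin{theorem}\label{main}
Let $p,q,r_1,\dots,r_k$ be distinct odd primes, with $k\ge1$ and $\{p,q\}\ne\{3,5\}$. Suppose that
\[ s=1-\kappa_p-\kappa_q-\sum_{j=1}^k\kappa_{r_j}>0. \]
Let $\mathcal N(X,\varepsilon)$ be the number of $n\le X$ such that $\binom{2n}{n}$ is prime to $pq$ and $v_{r_j}(n)\le\varepsilon\log X$ for every $j$.
\begin{enumerate}
\item For every $\varepsilon>0$ and all sufficiently large $X$, $\mathcal N(X,\varepsilon)\ge X^{s-\varepsilon}$.
\item If $\varepsilon(X)\to0$, then $\mathcal N(X,\varepsilon(X))\le X^{s+o(1)}$.
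\end{enumerate}
Consequently $\mathcal N(X,\varepsilon(X))=X^{s+o(1)}$ whenever $\varepsilon(X)\to0$ slowly enough.
\end{theorem}

For example, there are $X^{0.0259\ldots+o(1)}$ integers $n\le X$ for which
\[ \binom{2n}{n}=5^a M,\qquad \gcd(M,105)=1,\qquad 5^a=X^{o(1)}. \]
The same is true with $3^a$ in place of $5^a$. Almost all of these $n$ exceed $X^{s/2}$, so $a=o(\log n)$ along an infinite sequence.

\begin{proof}
For part 1, we may assume $p<q$ and $\varepsilon<s$. Run the chain of Section \ref{chain}. We first show that it seldom meets a bad position.

Let $x$ be the position at step $i$, and let $\mathsf h$ denote differential entropy with respect to Haar probability on $\Omega_i$. Then
\[ \mathsf h(x\mid X_i)\ge-d\log Q-d\lambda(T_{i-1})-C. \]
The position $x$ determines $V_{i,1}(X_i)$ up to $O(1)$ possibilities. So the mutual information of $x$ and $X_i$ is at least $d\log Q-D_i(1)-C$. Adding these, the relative entropy $-\mathsf h(x)$ of $x$ with respect to Haar measure is at most $D_i(1)+d\lambda(T_{i-1})+C$. Now pass to the partition of $\Omega_i$ into the bad positions and the rest. Whenever $\beta_i\le\gamma<1$, this gives
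\[ \mathbb P(x\text{ is bad})\le\frac{D_i(1)+d\lambda(T_{i-1})+C}{\log(1/\gamma)}. \]

By Theorem \ref{entropy} and Lemma \ref{tail}, the numerator has average at most $C$, independently of $L$. Choose $\gamma$ so small that $C/\log(1/\gamma)<\varepsilon/8$. By Proposition \ref{mostgood}, for large $L$ the steps with $\beta_i>\gamma$ have upper density less than $\varepsilon/8$. Fix such an $L$ with $Q^\varepsilon>2$. For large $N$ the expected number of bad positions is at most $\varepsilon N/2$. So with probability at least $1/2$ there are at most $\varepsilon N$ of them. Call such a run \emph{successful}.

Given the past, the chance that a position is good and a specified block is chosen is at most $Q^{-(s-\varepsilon)}$. The value of $X_1$ determines all the blocks. Summing over the possible sets of bad steps, the chance of a successful run with a specified value of $X_1$ is at most
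\[ 2^NQ^{-(s-\varepsilon)(N-1-\varepsilon N)}. \]
So for large $N$, successful runs produce at least $Q^{(s-3\varepsilon)N}$ values of $X_1$.

By Lemma \ref{descend}, the pair reached at time $1$ has an overlapping descendant at scale $2$. As explained in Section \ref{two}, it gives an integer $n$ with
\[ 2n\in[X_1,X_1+Q),\qquad 2n<Q^N,\qquad v_p(n)=v_q(n)=0. \]
Different values of $X_1$ give different $n$. At each step, with $\tau=T_{i-1}$, the integer $2n$ lies in $x_r+2\tau\xi+[-\tau,2\tau]$ for every $r\in\{r_1,\dots,r_k\}$. By \eqref{leg} and the definition of a clean block, a successful run therefore has
\[ v_r(n)\le\varepsilon N\log Q+(\varepsilon N+1)(\log Q+1)\le3\varepsilon N\log Q. \]
Taking $N=\lfloor\log X/\log Q\rfloor$ gives $\mathcal N(X,4\varepsilon)\ge X^{s-4\varepsilon}$ for large $X$. Since $\varepsilon$ is arbitrary, part 1 follows.

For part 2, note that every base $r$ digit of $n$ exceeding $r/2$ causes a carry. Let $e_r$ be the integer obtained from $n$ by keeping these digits and replacing the others by zero. Each $e_r$ has $o(\log X)$ nonzero digits, so there are $X^{o(1)}$ possibilities for the tuple $(e_r)$. Put $e_p=e_q=0$ and $X'=\lfloor X\rfloor+1$. For each of the $k+2$ primes $b$, we have $(n-e_b)/b(X')\in K_b$. By Lemma \ref{tube}, with $X'$ in place of $Q$, each tuple arises from at most $X^{s+o(1)}$ integers $n$.
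\end{proof}

\emph{Remark.} Theorem \ref{entropy} controls the positions only on average over the steps. It leaves open the possibility that at a few scales every available block causes a carry in the third base. To answer Graham's question by this route, one would have to exclude such scales altogether.

\end{document}
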